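\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{formal}{Theorem~\ref{thm:lengths} (formal)}

\newcommand{\Oh}{\widehat{O}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ld}{\mathsf{ld}}
\newcommand{\out}{\mathsf{out}}
\newcommand{\emit}{\mathsf{em}}
\newcommand{\viol}{\mathsf{viol}}
\newcommand{\kl}{\mathsf{kl}}
\newcommand{\cor}{\mathsf{cor}}
\newcommand{\err}{\mathsf{err}}
\newcommand{\dfc}{\mathsf{def}}
\newcommand{\Dcal}{\mathcal{D}}

\title{Enforcing Blossoms on Demand:\\ Approximate Maximum Matching in General Graphs\\ in $\epsilon^{-1-o(1)}\polylog n$ CONGEST Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

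\begin{document}
\maketitle

\begin{abstract}
Any distributed algorithm for $(1-\epsilon)$-approximate maximum cardinality matching needs $\Omega(1/\epsilon)$ rounds. For general graphs in the CONGEST model, the best known upper bound is $\tilde O(\epsilon^{-4})$, due to Izumi, Kitamura, and Yamaguchi (2025). We give a randomized algorithm that runs in $\epsilon^{-1-o(1)}\polylog n$ rounds, so the exponent of $1/\epsilon$ is optimal.

The algorithm has two parts. The first computes a nearly optimal dual solution for the fractional packing of augmenting paths. It runs a first-order method and discovers the necessary blossom inequalities during the run, by random walks. The second part uses a few such dual solutions to orient more and more of the graph, until the problem that remains is bipartite.
\end{abstract}

\section{Introduction}

\subsection{Background}

In the CONGEST model, the $n$ vertices of the input graph are processors, and in each round every edge carries $O(\log n)$ bits. We study the number of rounds needed to find a $(1-\epsilon)$-approximate maximum cardinality matching (MCM). There is a lower bound of $\Omega(1/\epsilon)$ rounds (see \cite{BKS} and \cite[Section~1.3]{IKY25}). For general graphs, the first upper bound polynomial in $1/\epsilon$ is due to Fischer, Mitrovi\'c, and Uitto~\cite{FMU22}. The best one we know of is $\tilde O(\epsilon^{-4})$, by Izumi, Kitamura, and Yamaguchi~\cite[Theorem~1.2]{IKY25}.

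Two obstacles separate these bounds. First, algorithms in the style of Hopcroft and Karp go through $1/\epsilon$ path lengths and spend at least $1/\epsilon$ rounds on most of them, so they cannot go below $\epsilon^{-2}$. Second, accelerated first-order methods need only $\tilde O(1/\epsilon)$ iterations on bipartite graphs~\cite{She17,AJJST22}, but in general graphs they face exponentially many blossom inequalities. A relevant blossom can have diameter $1/\epsilon$, so the algorithm cannot even afford to evaluate its inequality in every iteration.

\subsection{Our Results}

Our main tool is an accelerated algorithm that copes with the blossom inequalities.

\begin{theorem}[informal]\label{thm:lengths}
Given a matching and a parameter $k$, one can compute edge lengths in $k^{1+o(1)}\polylog n$ rounds such that every augmenting path has length at least $1$, while the paths of an optimal fractional packing of augmenting paths exceed length $1$ by at most $n/k$ in total.
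\end{theorem}

From these lengths we obtain an integral matching.

\begin{theorem}\label{thm:main}
For every $\epsilon\in(0,1/4]$, there is a randomized CONGEST algorithm that, with high probability, finds a $(1-\epsilon)$-approximate maximum matching of a general graph in
\[
\epsilon^{-1}\cdot 2^{O\left(\sqrt{\log(1/\epsilon)\log\log(1/\epsilon)}\right)}\cdot\log^{O(1)}n
\]
rounds.
\end{theorem}

The bound falls short of $\tilde O(1/\epsilon)$ by the subpolynomial factor. Also, randomness is used throughout, whereas the algorithm of \cite{IKY25} is deterministic apart from its calls to maximal matching.

\subsection{Related Works}

\paragraph{CONGEST Algorithms}
Table~\ref{tab} lists the main earlier bounds. An exact maximum matching can be found in $\tilde O(\mu(G))$ rounds~\cite{IKY24}, where $\mu(G)$ is its size.

\begin{table}[ht]
\centering
\caption{Rounds for $(1-\epsilon)$-approximate MCM in CONGEST, omitting $\polylog n$ factors.}\label{tab}
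\begin{tabular}{lll}
\hline
Citation & \#rounds & Input\\ \hline
\cite{AKO18} & $\epsilon^{-2}$ & bipartite\\
\cite{LPP15} & $2^{O(1/\epsilon)}$ & general\\
\cite{FMU22} & $\epsilon^{-63}$ & general\\
\cite{MS25} & $\epsilon^{-10}$ & general\\
\cite{IKY25} & $\epsilon^{-4}$ & general\\
\textbf{This work} & $\epsilon^{-1-o(1)}$ & general\\ \hline
\end{tabular}
\end{table}

\paragraph{Semi-Streaming and Sequential Algorithms}
The theorem of \cite{IKY25} also gives $O(\epsilon^{-4})$ semi-streaming passes. Terao~\cite{Ter26} and Chen~\cite{Chen26} reduced this to $O(\epsilon^{-2})$, and we do not pursue that model. A recent preprint~\cite{OAI26} reports an almost-linear-time sequential algorithm for exact MCM. Like our second part, it works with a bipartite graph between odd blocks and single vertices.

\paragraph{Origins of the Techniques}
Our solver is Nemirovski's mirror-prox method~\cite{Nem04}. We weight the primal regularizer by the size of the dual variables, an idea from Sherman's area convexity~\cite{She17}. Ventura and Eisenbrand~\cite{VE03} expressed by flows the blossom inequalities that are tight at a given matching. Our use of $O(\log n)$ flows for many sources follows the embedding of trees into $\ell_\infty$~\cite{LLR95} and the isolating cut lemma~\cite{LP20}. The averaging constraint resembles the subtour constraints of Gavish and Graves~\cite{GG78}. We also use multiplicative weights~\cite{AHK12}, XOR sketches~\cite{AGM12}, capacity doubling~\cite{BPS20}, and the vertex reduction of~\cite{AJJST22}. Lemma~\ref{lem:search} rests on the characterization of alternating distances by minimum-volume incoming edges from~\cite{IKY24,IKY25}.

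\section{Technical Outline}

\subsection{Notations and Terminologies}

The processors know $n$ and $\epsilon$. We may assume $\epsilon\ge 1/n$, so all parameters below are at most $\poly(n)$. ``With high probability'' (w.h.p.) means with probability $1-n^{-c}$ for an arbitrarily large constant $c$. For $k\ge4$, we write $\Oh(k)$ for $k\cdot2^{O(\sqrt{\log k\log\log k})}\log^{O(1)}n$. This notation is closed under composition.

A \emph{matching system} $(G,M)$ is a simple graph with a matching, and $N$ denotes $|V(G)|$. The graph may be virtual: each vertex is hosted by a processor, and each edge is either internal to a processor or carried by a link, with $O(1)$ edges per link.

We give each free vertex a dummy mate that has one \emph{half-edge}, i.e., an edge with a single end. A \emph{node} is a vertex together with its mate, and these two are its \emph{sides}. The non-matching edges and half-edges form a graph on the nodes. In it, an augmenting path is a simple path between two half-edges that uses both sides of each of its nodes. For a node set $U$, $\delta(U)$ is the set of edges and half-edges with exactly one end in $U$. For an edge vector $x$, we let $x(a)$ be its total at a side $a$, and $\ld(v)=x(\delta(v))/2$ is the \emph{load} of a node $v$.

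A \emph{packing} assigns weights $x_P\ge0$ to augmenting paths so that the induced edge vector has $\ld(v)\le\kappa_v$ at every node. The capacities $\kappa_v\in[0,1]$ equal $1$ unless stated otherwise. The \emph{value} of the packing is $\sum_Px_P$. \emph{Lengths} are nonnegative numbers on the non-matching edges, and matching edges have length $0$. For lengths $\ell_0$, let
\[
\OPT=\max\Big\{\sum_Px_P(1-\ell_0(P)) : x\text{ is a packing}\Big\}.
\]
A packing is \emph{fixed} if it has at most $N$ paths and is chosen before the algorithm runs. A basic optimal solution is an example.

To \emph{spread} node weights means to add to each non-matching edge half the weight of each matched end node and the whole weight of each free end node. Every augmenting path then gains exactly the total weight of its nodes.

We use four known CONGEST algorithms.
\begin{itemize}
\item[(K1)] A maximal matching can be found in $O(\log n)$ rounds w.h.p.~\cite{II86}.
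\item[(K2)] In $O(k\log n)$ rounds, a graph can be partitioned into connected clusters, w.h.p.\ of diameter $O(k\log n)$, so that each edge is cut with probability at most $1/k$~\cite{MPX13}.
\item[(K3)] In a bipartite graph, a fractional matching can be rounded to an integral one in $k\polylog n$ rounds, losing at most a $1/k$ fraction~\cite{AKO18}.
\item[(K4)] A maximum matching of a connected $N$-vertex graph can be found in $N\polylog n$ rounds w.h.p.~\cite{IKY24}. (For small $N$, repeat and keep the best result.)
\end{itemize}

\subsection{Edmonds' Search}

We recall the primal-dual search for a shortest augmenting path under lengths $\ell$~\cite{Edm65,Gab17}. It grows a forest from the free vertices, which are \emph{outer} at time $0$. The outer vertices are partitioned into \emph{top-level blossoms}, possibly singletons. All duals start at $0$. The dual $y(a)$ changes at rate $+1$, $-1$, or $0$ according as $a$ is outer, inner, or unreached. The dual $z(B)$ grows at rate $2$ while $B$ is a top-level blossom. The search maintains
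\begin{equation}\label{eq:dual}
\ell(ab)\ \ge\ y(a)+y(b)-\sum_{B\ni a,b}z(B)\quad\text{for every edge $ab$, with equality on $M$.}
\end{equation}

Suppose that an edge from an outer vertex $a$ to a vertex $b$ is tight. If $b$ is unreached, it becomes an inner child of $a$, and its mate becomes an outer child of $b$. If $b$ lies in another top-level blossom of the same tree, the resulting cycle is merged into one blossom and its inner vertices turn outer. If $b$ is outer in another tree, the search stops. Stopping at time $t$ yields an augmenting path of length $2t$.

Each blossom $B$ is factor-critical and contains $(|B|-1)/2$ edges of $M$. Its remaining vertex, the \emph{base}, was reached as an outer vertex, and $B$ spans a subtree of the forest rooted there. At time $t$ we have $|y(a)|\le t$ and $\sum_{B\ni a}z(B)\le2t$, and $y=t$ on free vertices.

\begin{lemma}\label{lem:path}
Let $Q$ be an alternating path from $a$ to $a'$ whose end edges are not in $M$. Suppose that at neither end does a blossom contain both the $Q$-edge and the $M$-edge. Then $\dfc_B(Q)=|M\cap E[B]|-|(M\triangle Q)\cap E[B]|$ is nonnegative for every blossom $B$, and
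\[
\ell(Q)\ge y(a)+y(a')+\sum_Bz(B)\,\dfc_B(Q).
\]
\end{lemma}
\begin{proof}
The set $(M\triangle Q)\cap E[B]$ is a matching, and $M\cap E[B]$ is a maximum matching of $B$. For the inequality, add \eqref{eq:dual} over $Q\setminus M$ and subtract it over $Q\cap M$.
\end{proof}

\subsection{Overview of Computing Lengths}

If augmenting paths were allowed to repeat nodes, packing them would be a flow problem. What this relaxation misses is that flow entering a blossom at its base must leave it somewhere else. This is a cut condition, so an auxiliary flow can certify it, but we cannot afford a separate flow for each possible base.

We instead use families of disjoint paths called \emph{legs}. One bundle of $O(\log n)$ flows certifies the condition for every blossom in which some leg runs from its start to the base and which meets no other leg. Legs are found by experiment. We sample \emph{probe} nodes and require each of them to emit twice its load. If a blossom is violated and its only probe is about as loaded as its base, then much of the emitted flow has to pass the base. A random walk along that flow therefore gives the right leg. Multiplicative weights identify heavily loaded nodes, and an \emph{averaging} constraint stops the solver from routing around the probes.

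We do not enforce all blossom inequalities. Those of one optimal dual solution, chosen in advance, are enough.

\subsection{Overview of Approximate MCM}

Under the computed lengths, many augmenting paths are almost shortest. Except near its midpoint, such a path follows the orientation that Edmonds' search gives to the graph. We fix this orientation and replace the blossoms by alternating trees. We then make the unoriented edges long and repeat. After $O(\sqrt{\log(1/\epsilon)}+\log\log n)$ repetitions, every path consists of two oriented halves joined by one edge. A last use of Theorem~\ref{thm:lengths} tells us where to sample these middle edges, and then a bipartite matching finds the halves.

\section{Proof of Theorem~\ref{thm:lengths}}

In this section, an edge is a non-matching edge or a half-edge.

\subsection{A Solver for Temporary Constraints}

The solver runs for $T$ steps on a graph with at most $N$ nodes. Each edge has a variable $x_e\ge0$ and a cost $c_e\in[-1,1]$. Constraints come in \emph{systems}. A system lives for an interval of steps, and its creation may depend on the past. It consists of the following.
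\begin{itemize}
\item On each edge $e$, $O(\log n)$ nonnegative \emph{flow variables} whose sum is at most $x_e$.
\item At each node, at most one \emph{scalar} in $[0,1]$.
\item At each node $v$, at least one and at most $O(\log n)$ \emph{rows} $A_r\xi\le b_r$, where $\xi$ is the vector of all variables. The coefficients lie in $[-1,1]$, and $b_r\in[0,1]$.
\end{itemize}
A row at $v$ involves only its \emph{scope}. This consists of $x_e$ and the system's flow variables for $e\in\delta(v)$, and at most two of the system's scalars at $v$ or its neighbors. Every scalar lies in some scope.

The first two items define the \emph{domain}, and the solver never leaves it. A \emph{comparator} $\xi^*$ gives each variable one value, constant in time, within the domain and with $x^*(\delta(v))\le2$ for all $v$. It need not satisfy the rows.

\begin{lemma}\label{lem:solver}
There are $C_0=O(\log^3n)$ and a deterministic algorithm that computes iterates $\xi_1,\dots,\xi_T$ and multipliers $H_r\ge0$ with the following properties. A step takes $\polylog n$ rounds per live system.
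\begin{itemize}
\item[(P1)] We always have $x_t(\delta(v))\le C_0$. For each row and each interval $J$ within its life, $\sum_{t\in J}(A_r\xi_t-b_r)\le C_0$.
\item[(P2)] For $X=\sum_tx_t$ and every comparator,
$\sum_rH_r(b_r-A_r\xi^*)-Tc^\top x^*\le-c^\top X+C_0N$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\zeta$ be a sufficiently small inverse polynomial in $n$. Put $L=\lceil3\log_2(1/\zeta)\rceil$ and $L'=1000L^2$. Each row has a dual variable $h_r$, initially $0$, and a \emph{scale} $m_r$, initially $\zeta$. Primal variables start at $0$. The \emph{weight} $\omega_j$ of a variable is the sum of $m_r$ over the live rows whose scope contains it, plus $1$ if it is some $x_e$. Define
\[
\kl(s,s')=(s+\zeta)\ln\frac{s+\zeta}{s'+\zeta}-s+s',\qquad
\Dcal\big((\xi,h),(\xi',h')\big)=\sum_j\omega_j\kl(\xi_j,\xi'_j)+\sum_r\frac{8L'(h_r-h'_r)^2}{m_r},
\]
where the sums range over live variables and rows. For $0\le s\le2$ we have $\kl(s,s')\le Ls+s'$. We also have $(s-s')^2\le2(\max\{s,s'\}+\zeta)\kl(s,s')$. For $w=(\xi,h)$, let $g(w)=(c+A^\top h,\ b-A\xi)$.

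After creations and expirations, step $t$ proceeds as follows.
\begin{enumerate}
\item \emph{Reset.} Each node groups its edges by $\lfloor\log_2\omega_{x_e}\rfloor$. If a group has $\sum x_e>20L$, all variables on its edges are set to $0$.
\item \emph{Mirror-prox.} Over the domain with $h\ge0$, let $\hat w$ minimize $\langle g(w),\cdot\rangle+\Dcal(\cdot,w)$, and let $w^+$ minimize $\langle g(\hat w),\cdot\rangle+\Dcal(\cdot,w)$. Output $\xi_t=\hat\xi$, add $\hat h$ to $H$, and move to $w^+$.
\item \emph{Doubling.} If $h_r>m_r$, double $m_r$.
\end{enumerate}
The minimizations separate over edges, scalars, and rows, so they are local.

\textbf{Magnitudes.} Assume inductively that $h_r\le m_r$ and $1+\sum_rm_r\le1/\zeta$. A node has at most $L$ groups, so $x(\delta(v))\le20L^2$ after the reset.

Consider a minimization whose linear coefficients are at most $3\omega_j$ in absolute value. If there are $q$ flow variables per system and edge, cap each of them at $e^3(\xi_j+\zeta)$ and cap $x_e$ at $e^3(x_e+(q+1)\zeta)$. Capping preserves the domain, and each term of the objective increases beyond its cap. Hence the minimizer obeys the caps, and $\sum_j(\xi_j+\zeta)\le L'$ over every scope.

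A dual update has the form $h_r\mapsto\max\{0,h_r+m_r(A_r\xi-b_r)/(16L')\}$, so its result is at most $2m_r$. Thus the coefficient bound holds in both minimizations, and doubling restores $h_r\le m_r$.

\textbf{Potential.} Let $w^*=(\xi^*,0)$ and $\Psi=\Dcal(w^*,w)+\sum_rm_r$, where the last sum includes expired rows. Initially $\Psi\le2NL$. Over a scope, $\sum_j\kl(\xi^*_j,\xi_j)\le6L+L'\le2L'$. So creating a row adds at most $3L'\zeta$, and all creations together add at most $1$. Expiration only removes terms.

A doubling lowers the dual term by at least $4L'm_r$ and raises the rest by at most $(2L'+1)m_r$. It therefore does not increase $\Psi$.

Resetting a variable changes its $\kl$ term by $(\xi_j^*+\zeta)\ln(1+\xi_j/\zeta)-\xi_j$. The flow variables of one system on $e$ have a common weight, and these weights sum over the systems to at most $\omega_{x_e}$. So resetting $e$ adds at most $\omega_{x_e}((2x_e^*+\zeta)L-x_e)$. An edge lies in at most two groups. A reset group with weights in $[2^i,2^{i+1})$ thus accounts for at most $2^{i+1}\cdot5L-2^i\cdot10L=0$.

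For mirror-prox, the optimality conditions of the two minimizations add up to
\[
\langle g(\hat w),\hat w-w^*\rangle\le\Dcal(w^*,w)-\Dcal(w^*,w^+)
+\big[\langle g(\hat w)-g(w),\hat w-w^+\rangle-\Dcal(\hat w,w)-\Dcal(w^+,\hat w)\big].
\]
The inner product in the bracket equals $(\hat h-h)^\top A(\hat\xi-\xi^+)-(\hat h-h^+)^\top A(\hat\xi-\xi)$. By Cauchy--Schwarz, either primal difference $\Delta\xi$ satisfies $(A_r\Delta\xi)^2\le4L'\sum_j\kl_j$, where $\kl_j$ is the corresponding divergence and $j$ ranges over the scope. Hence
\[
|\Delta h_r|\,|A_r\Delta\xi|\le\frac{8L'(\Delta h_r)^2}{m_r}+\frac{m_r}{8}\sum_j\kl_j ,
\]
and the bracket is nonpositive. The left side is $c^\top(x_t-x^*)+\hat h^\top(b-A\xi^*)$. Summing over the steps so far gives
\[
\Psi+\sum_tc^\top(x_t-x^*)+\sum_rH_r(b_r-A_r\xi^*)\le2NL+1 .
\]
This proves (P2). With $\xi^*=0$ it gives $\sum_rm_r\le2NL+1+TNL'$, which closes the induction.

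For (P1), note that $A_r\xi_t-b_r\le16L'(h_r^+-h_r)/m_r$. While $m_r$ is constant, these terms telescope to at most $32L'$, and $m_r$ takes at most $L$ values.

Finally, $O(\log n)$-bit messages suffice to evaluate $g$ within $\zeta^4$, with both ends of an edge using the same approximation. This keeps the coefficient bound $3\omega_j$ and adds at most $1$ to the final inequalities. Later sums are exchanged with the same precision, and their errors are absorbed in the same way.
\end{proof}

\begin{corollary}\label{cor:bip}
In a bipartite graph, a matching of size at least $\mu(G)-N/k$ can be found in $k\polylog n$ rounds.
\end{corollary}
\begin{proof}
Take the vertices as nodes, with $c\equiv-1$ and rows $x(\delta(v))\le1$. Compare with a maximum matching. Then $X/(T+C_0)$ is a fractional matching of size $\mu(G)-O(C_0N/T)$, and (K3) rounds it.
\end{proof}

\subsection{Three Kinds of Systems}

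We are given $\ell_0$ with values in $[0,1]$ and capacities $\kappa$. Set $c_e=\ell_0(e)$ on non-matching edges and $c_e=-1/2$ on half-edges. An augmenting path $P$ then costs $\ell_0(P)-1$.

\paragraph{The base system} This system lives throughout the run. For each node $v$ with sides $a,a'$, it has the \emph{balance rows} $\pm(x(a)-x(a'))\le0$ and the \emph{capacity row} $\ld(v)\le\kappa_v$.

\paragraph{Leg systems} A leg system is given by node-disjoint paths, its \emph{legs}. Let $d=O(\log n)$ be the length of the identifiers. The system has $d$ flows, each with one variable for each direction of each edge. Write $\out_j(v)$ for the net outflow of flow $j$ at $v$. A node on no leg has the rows $\pm\out_j(v)\le0$.

For a leg $v_1,\dots,v_s$, let $\chi\in\{\pm1\}^d$ encode the identifier of $v_1$, and define the \emph{emission} $\emit(v)=\sum_j\chi_j\out_j(v)$. With scalars $u_1,\dots,u_s$ and $u_0=0$, the rows at $v_i$ are
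\begin{equation}\label{eq:leg}
\emit(v_i)\ge0,\qquad u_i\le u_{i-1}+\tfrac12\emit(v_i),\qquad\ld(v_i)\le u_i .
\end{equation}

\paragraph{Averaging systems} Let $R$ be an integer that is a large constant times $\log n$. Given numbers $q_v\in[0,2R]$, each node independently rounds $q_v$ up or down to an integer $\tau_v$ with mean $q_v$. The system has one flow. Its row at $v$ is the following inequality divided by $2R$:
\begin{equation}\label{eq:avg}
(0.95q_v-\tau_v)\,\ld(v)\le\tfrac{R}{40}\,\out(v).
\end{equation}

\begin{lemma}\label{lem:valid}
Take a fixed packing for unit capacities. W.h.p., each of its subfamilies extends to a comparator that satisfies all balance rows and leg rows, and satisfies each averaging row with slack at least $q_v\ld(v)/(80R)$.
\end{lemma}
\begin{proof}
Consider any augmenting path $P$ and a leg system. On each leg that $P$ meets, mark the node of $P$ with the smallest index. Two consecutive marks on $P$ have sign vectors that differ in some coordinate $j$. Send one unit of flow $j$ along $P$ between them, from the $+1$ end to the $-1$ end. On the two outer segments send one unit of flow $1$, directed so that it adds $1$ to the emission of the mark. We call these the \emph{canonical flows} of $P$. Every mark emits $2$, and the flows are conserved at all other nodes.

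For a subfamily, add the canonical flows with weights $x_P$ and set $u_i=\min\{1,\frac12\sum_{i'\le i}\emit(v_{i'})\}$. A path through $v_i$ has its mark among $v_1,\dots,v_i$, so \eqref{eq:leg} holds.

Now consider an averaging system, conditioned on the past. For a subpath $Q$ of a path of the packing, $\mathbb{E}\,e^{-\tau(Q)/20}\le e^{-0.975q(Q)/20}$. Hence $0.975q(Q)-\tau(Q)\le R/40$ except with probability $e^{-R/800}$. By a union bound this holds for all subpaths and systems. Along $P=v_1,v_2,\dots$, put $\phi_0=0$ and $\phi_i=\max\{0,\phi_{i-1}+0.975q_{v_i}-\tau_{v_i}\}\le R/40$. Send $40\phi_i/R$ forward from $v_i$. The weighted sum of these flows has the stated slack.
\end{proof}

\subsection{The Schedule}

Let $T=p^\Lambda\ge C_0$, with $p$ and $\Lambda$ chosen later. For $0\le j\le\Lambda$, partition time into \emph{level-$j$ intervals} of $p^j$ steps. An interval $I$ of level $j\ge1$ consists of $p$ intervals of level $j-1$, its \emph{blocks}. A subscript $J$ denotes a sum over the steps of $J$, as in $X_J$ and $\ld_J$. For every such $I$ we do the following.

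\paragraph{At the start of a block $J$} For each power of two $\Gamma\in[1,4T]$, node $v$ computes
\[
w_v=\prod_{J'}\Big(1+\frac{\min\{\ld_{J'}(v),\Gamma\}}{20\Gamma}\Big),
\]
where $J'$ ranges over the earlier blocks of $I$. For each integer $0\le i\le p+\lceil\log_2N\rceil$, create an averaging system with $q_v=2R\min\{1,w_v/2^i\}$. From the nodes with $\tau_v\ge1$, draw $\Theta(R\log n)$ independent samples, each at rate $1/(3R)$. Each sample defines a \emph{probe system}: the leg system whose legs are the sampled single nodes, called \emph{probes}. All these systems live during $J$.

\paragraph{At the end of $J$} For each probe system and each power of two $\gamma\le\poly(n)$, repeat the following experiment $\Theta(\log n)$ times. Flows are summed over $J$.

A probe $v$ with sign vector $\chi$ sets $s_j=\max\{0,\chi_j\out_j(v)\}$. If $\sum_js_j\le\gamma$, it picks $j$ with probability $s_j/\gamma$, and nothing with the remaining probability. Having picked $j$, it starts a walk in the flow $\Phi$, which is flow $j$ if $\chi_j=1$ and its reversal otherwise. At a node with total inflow $\Phi^-$ and outflow $\Phi^+$, the walk takes each outgoing arc $e$ with probability $\Phi(e)/\max\{\Phi^-,\Phi^+\}$, and otherwise \emph{halts}. It also ends when it leaves by a half-edge, or after a number of moves drawn uniformly from $\{1,\dots,|J|\}$.

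Each node belongs to the first walk that reaches it, with ties broken arbitrarily. A walk is cut off just before it would enter a node of another walk. Its leg is the path from its start to its last node in the tree of its first visits. These legs form a new leg system, which lives until $I$ ends.

\medskip
At any time $p^2\polylog n$ systems are alive. An experiment takes $O(|J|)$ rounds, because its walks are node-disjoint. The whole run thus takes $Tp^2\polylog n$ rounds.

\subsection{Every Fixed Blossom Inequality Is Nearly Satisfied}

Before the run, fix a node set $U$, a node $v^*\in U$, and a side $a^*$ of $v^*$. Let $\delta^\circ$ consist of the edges of $\delta(U)$ not incident to $a^*$. Put
\[
f_J=\ld_J(v^*),\qquad o_J=X_J(\delta^\circ),\qquad\viol(J)=f_J-o_J,\qquad C_1=20dC_0 .
\]
The balance rows give
\begin{equation}\label{eq:cut}
X_J(\delta(U))\le f_J+o_J+C_0 .
\end{equation}
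A leg system \emph{captures} $U$ if exactly one leg meets $U$, and this leg starts in $U$ and reaches $v^*$ without leaving $U$.

\begin{lemma}\label{lem:captured}
If a leg system capturing $U$ is alive throughout $J$, then $\viol(J)\le C_1|U|$.
\end{lemma}
\begin{proof}
Define $\emit$ on all of $U$ by the sign vector of that leg. Then $\sum_{v\in U}\emit_J(v)\le X_J(\delta(U))$. We bound the sum from below by Lemma~\ref{lem:solver}~(P1). If $v^*=v_i$, the last two rows of \eqref{eq:leg} show that $v_1,\dots,v_i$ contribute at least $2f_J-2(i+1)C_0$. Every other node contributes at least $-dC_0$. Now apply \eqref{eq:cut}.
\end{proof}

For a block $J$ and a value $\Gamma$, let $\bar f_J=\sum_{v\in U}w_v\ld_J(v)/w(U)$, with the weights from the start of $J$. Call $J$ \emph{revealing} if, for some $\Gamma$,
\begin{equation}\label{eq:reveal}
1.8\bar f_J\ \ge\ 0.15f_J+1.15o_J+2C_1|U| .
\end{equation}

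\begin{lemma}\label{lem:reveal}
W.h.p., a leg system capturing $U$ is created at the end of every revealing block.
\end{lemma}
\begin{proof}
For each $\Gamma$, consider the averaging system with $i=\lceil\log_2w(U)\rceil$. On $U$, its vector $q$ is proportional to $w$, and $R\le q(U)\le2R$. W.h.p.\ we have $1\le\tau(U)\le1.05q(U)$, and every $v\in U$ with $\tau_v\ge1$ is the only probe in $U$ in one of the associated probe systems.

Take a $\Gamma$ satisfying \eqref{eq:reveal}, and let $v$ maximize $\ld_J$ among these nodes. Sum \eqref{eq:avg} over $U$ and $J$, and divide by $q(U)$:
\[
0.95\bar f_J\le1.05\,\ld_J(v)+\tfrac1{40}X_J(\delta(U))+2C_0|U| .
\]
In the probe system that isolates $v$, the total $s=\sum_js_j$ of $v$ therefore satisfies
\[
s\ge\emit_J(v)\ge2\,\ld_J(v)-4C_0\ge1.8\bar f_J-0.05(f_J+o_J)-9C_0|U| .
\]
Let $Y=f_J+o_J+C_1|U|$. Each flow is conserved up to $C_0$ at the other nodes of $U$, so $s\le X_J(\delta(U))+dC_0|U|\le Y$. Consider an experiment with $\gamma\in[4Y,8Y]$.

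First ignore the cutting off, so that the walks are independent. Within one flow $\Phi$, a walk starts at a node with probability at most $\max\{0,\Phi^+-\Phi^-\}/\gamma$. By induction on the number of moves, a node receives at most $\max\{\Phi^-,\Phi^+\}/\gamma$ visits in expectation, and an arc $e$ at most $\Phi(e)/\gamma$ traversals. The other probes lie outside $U$, and each flow is used in two directions. So the probability that another walk enters $U$ is at most $2X_J(\delta(U))/\gamma\le1/2$.

The walk of $v$ starts with probability $s/\gamma$. We exclude three events.
\begin{itemize}
\item It uses an edge of $\delta^\circ$. This has probability at most $o_J/\gamma$.
\item It halts in $U$. It cannot halt at $v$, so this has probability at most $dC_0|U|/\gamma$.
\item It is in $U$ when its time runs out. It visits $U$ at most $C_0|J||U|/\gamma$ times in expectation, so this has probability at most $C_0|U|/\gamma$.
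\end{itemize}
By \eqref{eq:reveal}, the walk starts and avoids all three events with probability at least $0.1Y/\gamma\ge1/80$.

Suppose this happens and no other walk enters $U$. Then the walk of $v$ leaves $U$ only from $v^*$. Even after cutting off, its last node is $v^*$ or lies outside $U$. The new system thus captures $U$. Each repetition succeeds with probability at least $1/160$.
\end{proof}

\begin{lemma}\label{lem:blossom}
W.h.p., $\viol([1,T])\le C|U|$, where $C=pC_1\cdot O(\log^2T)^{\Lambda}$.
\end{lemma}
\begin{proof}
The capacity row gives $f_J\le|J|+C_0\le2T$, so we may assume $|U|\le T$. We show by induction that $\viol(I)\le V_j|U|$ for all intervals $I$ of level $j$, where $V_0=C_1$ and $V_j=O(\log^2T)V_{j-1}+(2p+1)C_1$.

The first revealing block of $I$, if there is one, contributes at most $V_{j-1}|U|$. The blocks after it contribute at most $C_1|U|$ together, by Lemmas~\ref{lem:captured} and~\ref{lem:reveal}. Let $\mathcal J$ be the set of blocks before it, or all blocks if none is revealing.

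Call $\Gamma$ \emph{popular} if at least $800\ln T$ blocks of $\mathcal J$ have $f_J\in(\Gamma/2,\Gamma]$. Let $\Gamma$ be the largest popular value, or $1/2$ if there is none. Only $O(\log^2T)$ blocks of $\mathcal J$ have $f_J>\Gamma$, and the induction hypothesis covers them. Let $f$, $o$, and $\bar f$ be the sums of $f_J$, $o_J$, and $\bar f_J$ over the other blocks of $\mathcal J$. It remains to show $f-o\le2pC_1|U|$. This is clear if $\Gamma=1/2$.

Otherwise, follow the share $w_{v^*}/w(U)$, which starts at $1/|U|$ and never exceeds $1$. In a block with $f_J>\Gamma$, the weight of $v^*$ grows by the largest possible factor, so the share does not drop. In any other block, the share is multiplied by at least $\exp((0.95f_J-\bar f_J)/(20\Gamma))$. Popularity gives $f\ge400\Gamma\ln T$, and hence
\[
\bar f\ge0.95f-20\Gamma\ln|U|\ge0.9f .
\]
No block of $\mathcal J$ satisfies \eqref-free inequality~(\ref{eq:reveal}). Summing, we get $1.62f\le0.15f+1.15o+2pC_1|U|$, which implies the claim.
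\end{proof}

\begin{lemma}\label{lem:value}
W.h.p., $-c^\top X\le T\cdot\OPT+O(CN)$.
\end{lemma}
\begin{proof}
By LP duality there are node weights $\pi^*_v\in[0,1]$ with $\sum_v\kappa_v\pi^*_v=\OPT$ and $\ell_0(P)+\pi^*(P)\ge1$ for all augmenting paths. Spread them onto $\ell_0$ to obtain $\ell^*$. Edmonds' search for $\ell^*$ reaches time $1/2$; let $y,z$ be its duals there. They do not depend on our random choices.

For a blossom $B$, let $U$ be the set of nodes meeting $B$, let $v^*$ contain the base, and let $a^*$ be the mate of the base. Every edge of $\delta^\circ$ leaves $B$. Write $\ld$ for loads under $X$. Counting edge ends in $B$, and using the balance rows and Lemma~\ref{lem:blossom}, we get
\[
X(E[B])\le\sum_{v\subseteq B}\ld(v)+\tfrac12\big(\ld(v^*)-X(\delta^\circ)+C_0|B|\big)\le\sum_{v\subseteq B}\ld(v)+C|B| .
\]
Multiply \eqref{eq:dual} by $X_e$ and sum over the non-matching edges. Since $\sum_Bz(B)|B|\le N$,
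\[
\sum_e\ell^*(e)X_e\ge\sum_ay(a)X(a)-\sum_Bz(B)\sum_{v\subseteq B}\ld(v)-CN .
\]
Replace each $X(a)$ by the load of its node, at a total cost of $O(C_0N)$. Matched nodes then cancel by the equality in \eqref{eq:dual}, and each free node leaves $\ld(v)/2$. Thus $\sum_e\ell^*(e)X_e$ is at least half the total of $X$ on half-edges, minus $O(CN)$. On the other hand, the base rows give $\sum_e(\ell^*(e)-\ell_0(e))X_e\le T\cdot\OPT+O(C_0N)$. Subtracting proves the lemma.
\end{proof}

\subsection{From Multipliers to Lengths}

\begin{formal}
Given $(G,M)$, lengths $\ell_0\le1$, capacities $\kappa$, and $k\ge4$, one can compute lengths $\ell\ge\ell_0$ and node weights $\pi\ge0$ in $\Oh(k)$ rounds with the following properties.
\begin{itemize}
\item[(P1)] Every augmenting path has $\ell(P)\ge1$.
\item[(P2)] For a fixed optimal packing $x^*$, w.h.p.\ $\sum_Px^*_P(\ell(P)-1)\le N/k$.
\item[(P3)] For a fixed packing $x$ for unit capacities, w.h.p.\ every subfamily $\mathcal P$ of its paths satisfies
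\[
\sum_{P\in\mathcal P}x_P\big(1-\ell_0(P)-\pi(P)\big)+\sum_v\kappa_v\pi_v\le\OPT+N/k .
\]
\end{itemize}
\end{formal}

\begin{proof}
Let $\bar c=Tc+A^\top H$ be the vector of reduced costs, where $c$ is zero on flows and scalars. Lemmas~\ref{lem:solver} and~\ref{lem:value} give a bound $\mathcal E=O(CN)$ such that, w.h.p., every comparator satisfies
\begin{equation}\label{eq:regret}
H^\top(b-A\xi^*)-Tc^\top x^*=H^\top b-\bar c^\top\xi^*\le T\cdot\OPT+\mathcal E .
\end{equation}
Let $T\pi_v$ be the multiplier of the capacity row of $v$. Lemma~\ref{lem:valid} and \eqref{eq:regret} give (P3) with error $\mathcal E/T$. To define $\ell$, we introduce three kinds of \emph{corrections}.

\emph{Edges.} Minimize $\bar c^\top\xi$ over the variables of an edge $e$, within the domain and with $x_e=1$. Let $\cor(e)\ge0$ be the negative part of the minimum.

\emph{Averaging rows.} A row $r$ at $v$ gives $v$ the correction $H_rq_v/(2R)$.

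\emph{Legs.} For a leg $v_1,\dots,v_s$, let $\alpha_i$ and $\beta_i$ be the multipliers of the second and third rows in \eqref{eq:leg}. Put $\alpha_{s+1}=0$ and $\bar\alpha_i=\min_{i'\le i}\alpha_{i'}$. Node $v_i$ gets the correction $\max\{0,\beta_i-\bar\alpha_i+\bar\alpha_{i+1}\}$. Computing it takes one sweep along the leg.

We bound the leg corrections first. The reduced cost of $u_i$ is $\alpha_i-\alpha_{i+1}-\beta_i$; let $\err_i$ be its negative part. The gaps $g_i=\alpha_i-\bar\alpha_i\ge0$ satisfy $g_1=0$ and $g_{i+1}\le g_i+\err_i$. So the correction of $v_i$ is at most $\err_i+g_i-g_{i+1}$, and the corrections of the leg sum to at most $\sum_i\err_i$.

Obtain $\ell$ from $\ell_0$ by adding $\pi$ and $1/T$ times all corrections. Node weights are spread, and the correction of a half-edge counts as a weight of its node.

\textbf{Proof of (P1)}: Let $\xi_P$ consist of the indicator of $P$, its canonical flows in all leg systems, and zero elsewhere. Then
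\[
-\sum_{e\in P}\cor(e)\le\bar c^\top\xi_P=T(\ell_0(P)-1)+\sum_rH_rA_r\xi_P .
\]
Capacity rows contribute $T\pi(P)$ to the last sum, and averaging rows contribute at most their corrections on $P$. A leg whose mark is $v_{i_0}$ contributes at most $\sum_{v_i\in P}\beta_i-\alpha_{i_0}$. Since $\alpha_{i_0}\ge\sum_{i\ge i_0}(\bar\alpha_i-\bar\alpha_{i+1})$ and these terms are nonnegative, this is at most the leg's corrections on $P$. All other rows contribute $0$. Hence $\ell(P)\ge1$.

\textbf{Proof of (P2)}: Form a comparator as follows. On each edge with $\cor(e)>0$, take $x^*_e$ times the minimizing assignment. Set to $1$ the scalars with negative reduced cost, and set everything else to $0$. Then \eqref{eq:regret} reads
\[
T\sum_v\kappa_v\pi_v+\sum_ex^*_e\cor(e)+\sum_{\text{legs}}\sum_i\err_i\le T\cdot\OPT+\mathcal E .
\]
Next apply \eqref{eq:regret} to the extension $\xi^*$ of $x^*$ from Lemma~\ref{lem:valid}. It satisfies all rows, and $H^\top(b-A\xi^*)\le\mathcal E$. By the slack in that lemma, the averaging corrections, weighted by the loads of $x^*$, total at most $40\mathcal E$. Together,
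\[
\sum_Px^*_P(\ell(P)-\ell_0(P))\le\OPT+41\mathcal E/T .
\]
Since $\OPT=\sum_Px_P^*(1-\ell_0(P))$, this is (P2) with error $41\mathcal E/T$.

\textbf{Parameters}: We need $41\mathcal E/T\le N/k$. That is, we need $p^{\Lambda-1}\ge T_0\cdot O(\log^2T)^\Lambda$ for some $T_0=k\polylog n$, which we may take larger than any fixed constant. Choose
\[
\Lambda=1+\Big\lceil\sqrt{\log T_0/\log\log T_0}\Big\rceil,\qquad p=\big\lceil T_0^{1/(\Lambda-1)}\log^5T_0\big\rceil .
\]
Then $\log T=O(\log T_0)$, the requirement holds, and $Tp^2=\Oh(T_0)=\Oh(k)$.
\end{proof}

\section{From Lengths to Augmenting Paths}

\subsection{Edmonds' Search in CONGEST}

\begin{lemma}\label{lem:search}
Suppose that the lengths are positive integers and every augmenting path is longer than $2t_0$, where $t_0\ge1$. The forest, the top-level blossoms, and the duals $y$ of Edmonds' search at time $t_0$ can be computed in $O(t_0)$ rounds w.h.p.
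\end{lemma}
\begin{proof}
Let $g(a)$ be the time at which $a$ is reached. Once $a$ is outer, $d(a)=t-y(a)$ stays constant. It equals $g(a)$ if $a$ is reached as an outer vertex, and $2t'-g(a)\ge t'$ if $a$ turns outer at time $t'$. An unreached node is reached at the smallest time $d(a)+\ell(ab)$ over the edges $ab$ entering it.

Define the \emph{volume} of a non-matching edge $ab$ with both ends outer by time $t_0$ as $\nu=d(a)+d(b)+\ell(ab)$. Since $g(a)\le d(a)$ and $g(a)\le d(b)+\ell(ab)$,
\begin{equation}\label{eq:causal}
d(b)<\nu-g(a),\qquad g(a)\le d(a)\le\nu-g(a).
\end{equation}

Let $S(a)$ be the subtree rooted at $a$, and let $v$ be reached as an inner vertex with mate $v'$. We claim that $v$ turns outer at time $\nu/2$, where $\nu$ is the least volume of an edge leaving $S(v')$, provided that $\nu\le2t_0$; otherwise it stays inner. Indeed, the merge that absorbs $v$ at time $t'$ is caused by such an edge of volume $2t'$. Conversely, until $v$ is absorbed, no blossom contains such an edge $ab$. As $y$ grows at rate at most $1$, \eqref{eq:dual} gives $\ell(ab)\ge2t-d(a)-d(b)$ at all those times $t$. If $v$ is still inner at time $t_0$, the inequality is strict, because otherwise a merge would occur.

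Give each edge a random $O(\log n)$-bit string. Let $\sigma_\nu(a)$ be the XOR of the strings of the volume-$\nu$ edges, taken once for each end in $S(a)$. W.h.p., it is nonzero exactly when such an edge leaves $S(a)$.

The algorithm runs in ticks $r=0,1,\dots,\lfloor2t_0\rfloor$ of $O(1)$ rounds each. In tick $r$, the nodes with $g=r\le t_0$ join the forest. Each vertex $a$ of the forest then computes $\sigma_\nu(a)$ for $\nu=r+g(a)$ and sends it to its parent. Within a node, $v'$ goes first. If $\sigma_\nu(v')\ne0$ for the first time and $\nu\le2t_0$, its inner mate sets $d(v)=r$ before computing its own sketch. New values of $d$ are announced to the neighbors.

By \eqref{eq:causal}, $a$ knows its own edges of volume $\nu$ in time. A child $b$ in another node has $g(b)>g(a)$. So it has sent $\sigma_\nu(b)$ in an earlier tick, unless $\nu<2g(b)$, in which case $\sigma_\nu(b)=0$ by \eqref{eq:causal}. Correctness follows by induction on $r$. Finally, a matching edge lies in a blossom exactly when both its ends are outer, and the bases inform their blossoms along the forest, whose depth is $O(t_0)$.
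\end{proof}

\subsection{Extending a Partial Orientation}

A \emph{labeling} of $(G,M)$ marks every free vertex \emph{plus}. Each matching edge is either unlabeled or has one plus end and one \emph{minus} end. We require that every non-matching edge at a minus vertex leads to a plus vertex.

Along an augmenting path, call a labeled edge \emph{forward} if it is entered at its minus end, and \emph{backward} otherwise. The edges of the path meet the requirement if and only if its matching edges appear in the order
\begin{equation}\label{eq:pattern}
\text{forward edges, then unlabeled edges, then backward edges.}
\end{equation}
In this subsection, $D$ rounds suffice for a broadcast to all vertices.

\begin{lemma}\label{lem:label}
Given a labeled system $(G,M)$, integers $K,Q\ge4$, and $\theta\ge1$, one can compute in $\Oh(KQ)+O(D)$ rounds a labeled system $(G',M')$ with at most $2N$ vertices and no more edges per link, such that:
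\begin{itemize}
\item[(P1)] Suppose that $(G,M)$ has a packing of value $F\ge N/K$ whose paths have at most $\theta$ unlabeled edges each. With probability at least $1/3$, $(G',M')$ has a packing of value $F/4$ whose paths have at most $1+\theta/Q$ unlabeled edges each.
\item[(P2)] For any $K'$, a matching of $G'$ of size $|M'|+\gamma$ can be turned w.h.p.\ into a matching of $G$ of size at least $|M|+\gamma-N/K'$, in $O(KQ)+K'\polylog n$ rounds.
\end{itemize}
\end{lemma}

\begin{proof}
Put $W=1000K$ and $\lambda=4000QW$. Give each matched node the weight $1/(4K)$, plus $1/(4\theta)$ if it is unlabeled, and spread these weights to obtain $\ell_0$. Apply Theorem~\ref{thm:lengths} with $k=\lambda$, and set $\hat\ell(e)=\lfloor\lambda\ell(e)\rfloor+1$. Every augmenting path has $\hat\ell(P)>\lambda$.

Choose $t_0\in[\lambda/2-W,\lambda/2]$ and $\Delta\in[100W,200W]$ uniformly and independently. Only $\lfloor2t_0\rfloor$ and $\lfloor t_0-\Delta\rfloor$ need to be broadcast. Run the search for $\hat\ell$ until time $t_0$. Call a top-level blossom \emph{early} if its base has $y\ge\Delta$.

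We \emph{flatten} each early blossom $B$. Delete its internal edges. For each $a\in B$ other than the base, add a vertex $a^-$ that is matched to $a$ and adjacent to the parent of $a$. The processor of $a$ hosts $a^-$, and the new non-matching edge uses the link of the deleted parent edge. Label $B$ plus. Label the new vertices, and the mate of the base if it has one, minus. All other vertices keep their labels. Finally, delete the non-matching edges that violate the labeling requirement. This gives $(G',M')$.

\textbf{Proof of (P1)}: The given packing has total $\ell_0$-length at most $F/2$, so $\OPT\ge F/2$. Hence a fixed optimal packing $x^*$ has value at least $F/2$. Its paths have $\ell_0(P)\le1$, so they have at most $4K+1$ non-matching edges. By Theorem~\ref{thm:lengths}~(P2), the weighted average of $\hat\ell(P)-\lambda$ is at most $2K+4K+1\le W/100$. So paths with $\hat\ell(P)\le\lambda+W/10$ carry at least $90\%$ of $x^*$. Fix such a path $P$. We exclude two events.

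The first is that $\dfc_B(P)>0$ for some top-level blossom $B$ at time $t_0$. By Lemma~\ref{lem:path} at time $\lambda/2$, the times at which this happens have measure at most $W/20$. So the event has probability at most $1/20$. If $\dfc_B(P)=0$, then each of $M$ and $M\triangle P$ has at most one edge leaving $B$. In that case $P$ either avoids $B$ or meets it in a single subpath with the base as an end.

For the second event, use the duals at time $t_0$. Let $e_1,\dots,e_m$ be the matching edges of $P$ that lie in no blossom. The two ends of each have opposite values of $y$. Let $\sigma_i$ be the value at the end where $P$ leaves $e_i$, and put $\sigma_0=t_0$ and $\sigma_{m+1}=-t_0$. By Lemma~\ref{lem:path}, the segment between $e_i$ and $e_{i+1}$ has length at least $\sigma_i-\sigma_{i+1}$, and its length is nonnegative. The same holds for the two end segments. Therefore
\[
\sum_i\max\{0,\sigma_{i+1}-\sigma_i\}\le\hat\ell(P)-2t_0\le2.1W .
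\]
The second event is that the sequence $\sigma$ crosses $\Delta$ or $-\Delta$ upward. Its probability is below $1/20$.

Suppose that neither event occurs. Then $P$ has three consecutive parts. The first passes only through early blossoms and the mates of their bases, entering each blossom at its base. The third does the same in reverse. The middle part $P^\circ$, which may be empty, consists of vertices that kept their labels. Replace each passage through an early blossom by the corresponding path in its flattened tree. The first part becomes forward and the third backward, while $P^\circ$ obeys \eqref{eq:pattern} as a subpath of $P$. So the new path obeys \eqref{eq:pattern} and lies in $G'$. All such paths through an early blossom use its base, so the capacities are respected.

Each vertex of $P^\circ$ is unreached or was reached after time $t_0-\Delta$, and so has $|y|\le\Delta$. By Lemma~\ref{lem:path}, the two portions of $P$ that join its ends to $P^\circ$ have length at least $t_0-\Delta$ each. Hence $\hat\ell(P^\circ)\le2.1W+2\Delta\le403W$. Every unlabeled edge of $P^\circ$, except possibly the last, is followed in $P^\circ$ by an edge of length at least $\lambda/(8\theta)$. Their number is thus at most $1+3224\,\theta W/\lambda\le1+\theta/Q$.

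In expectation, more than $3/4$ of $x^*$ survives. So half of it survives with probability at least $1/2$. Allowing for failures of the subroutines gives (P1).

\textbf{Proof of (P2)}: Suppose that the matching has $e_B$ edges leaving a flattened blossom $B$. Every edge of the flattened tree has an end in $B$ and an end among the $|B|-1$ new vertices. So the matching has at most $|B|-\max\{e_B,1\}$ edges in this tree. Discard them, and let each $B$ discard all but one of its leaving edges. This loses at most $\sum_B(|B|-1)$ edges.

Each $B$ is factor-critical, so we can then add $(|B|-1)/2$ edges inside it. Since $|M'|=|M|+\sum_B(|B|-1)/2$, the result has size at least $|M|+\gamma$. If $|B|\le K'$, we find the internal edges by (K4). For each of the at most $N/K'$ larger blossoms, we discard its last leaving edge too and use $M\cap E[B]$.
\end{proof}

\subsection{The Fully Labeled Case}

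\begin{lemma}\label{lem:full}
Let $K\ge4$ be a power of two. Suppose that $(G,M)$ has no unlabeled edge and has a packing of value $F\ge N/K$. In $\Oh(K)$ rounds one can find a matching whose expected size, conditioned on an event of high probability, is $|M|+\Omega(F/\log K)$.
\end{lemma}

\begin{proof}
By \eqref{eq:pattern}, every augmenting path has exactly one edge between two plus vertices, its \emph{bridge}. We may take the packing to be fixed. Let $r=\log_2K$.

\textbf{Step 1: Locating bridges.} For each plus vertex $a$, add a matched pair $a_1a_2$ and the edge $aa_1$. Replace each plus--plus edge $ab$ by $a_2b_2$. The augmenting paths are the same as before, and a path uses the new node of $a$ exactly when $a$ is an end of its bridge. Give this node the capacity $\kappa_a=1/K$, and give the old nodes capacity $1$.

Repeat the following $4r$ times. Apply Theorem~\ref{thm:lengths} with $\ell_0=0$ and $k=60K$, so that its error is at most $F/20$. Then double each $\kappa_a<1$ whose node has $\pi\ge1/4$. Let $F'$ be the value of $\OPT$ for the final capacities. It bounds all earlier values.

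The new nodes on a path are doubled in at most $2r$ repetitions. So in some repetition, paths of total weight at least $F/2$ contain no doubled node. On each of them, the nodes of capacity below $1$ have total $\pi$ at most $1/2$. Property (P3) for these paths gives $F/4\le F'+F/20$, so $F'\ge F/5$. Property (P3) for the empty family shows that a repetition raises $\sum_a\kappa_a$ by at most $4(F'+F/20)\le5F'$. Thus finally $\sum_a\kappa_a\le F+20rF'\le25rF'$.

Return to $G$. Let $x'$ be a packing of value $F'$ in which each $a$ is a bridge end with weight at most $\kappa_a$. The vector $\xi=\mathbf 1_M+\sum_Px'_P(\mathbf 1_{M\triangle P}-\mathbf 1_M)$ is a fractional matching. We claim that $(\mathbf 1_M+\xi)/2$ has weight at most $(|S|-1)/2$ inside every odd set $S$. If $M$ has $(|S|-1)/2$ edges in $S$, then no $M\triangle P$ has more. Otherwise $M$ has at most $(|S|-3)/2$, and $\xi$ has weight at most $|S|/2$ there.

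By Edmonds' description of the matching polytope~\cite{Edm65}, this midpoint is the mean of a random matching. Its symmetric difference with $M$ gives a random family $\mathcal Q$ of disjoint augmenting paths. We have $\mathbb E|\mathcal Q|\ge F'/2$, and each $a$ is a bridge end in $\mathcal Q$ with probability at most $\kappa_a$. This family is used only in the analysis.

\textbf{Step 2: A bipartite instance.} Start from the bipartite graph between minus and plus vertices. For each plus vertex $a$, define two \emph{requests} on the minus side. One is adjacent only to $a$, and the other to the plus neighbors of $a$. Call a set of requests \emph{independent} if some matching covers it together with all minus vertices. This is a contraction of a transversal matroid. For such a matching, whenever both requests of $a$ are covered, we can replace their two edges by one plus--plus edge of $G$. Each such $a$ is a gain of one over $M$.

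The algorithm samples each plus vertex $a$ independently with probability $\rho\kappa_a$, where $\rho=1/(200r)$. Let $Z$ be the set of requests of the sampled vertices. Then $\mathbb E|Z|\le F'/4$.

Call $a$ \emph{good for} a set $Y$ if adding its requests raises the rank of $Y$ by $2$. Choose one bridge end from each path of $\mathcal Q$. Their requests are jointly independent, so by submodularity at most $|Y|$ of these vertices are not good for $Y$. Taking expectations over $\mathcal Q$, the vertices good for $Y$ have total $\kappa$ at least $F'/2-|Y|$. Whether $a$ is sampled is independent of the rest of $Z$. So the expected number of sampled vertices that are good for the rest of $Z$ is at least
\[
\rho\,(F'/2-\mathbb E|Z|)\ge\rho F'/4\ge F/(4000r).
\]
The requests of these vertices belong to every basis of $Z$.

Let $K'=32000rK$. Apply Corollary~\ref{cor:bip} to the bipartite graph with the requests $Z$, with additive error $N/K'$. In the symmetric difference with $M$, augment along the augmenting paths with at most $K'$ vertices. There are at most $3N/K'$ longer ones. The result covers all minus vertices and an independent subset of $Z$ whose size is within $4N/K'\le F/(8000r)$ of the rank. This subset extends to a basis, so it misses at most that many requests of good vertices. The expected gain is therefore at least $F/(8000r)$.
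\end{proof}

\section{Approximate MCM in CONGEST}

\begin{lemma}\label{lem:gain}
Let $k\ge1$ be a power of two, and suppose that $\mu(G)-|M|\ge N/k$. If broadcast and convergecast take $D$ rounds, then in $\Oh(4k)+D\polylog n$ rounds one can find a matching that is never smaller than $M$ and has expected size at least $|M|+N/\Oh(4k)$.
\end{lemma}
\begin{proof}
There are $N/k$ disjoint augmenting paths, and at least $N/(2k)$ of them have at most $k$ matching edges. Start with all matching edges unlabeled. Put $s=\lceil\sqrt{\log_2k}\rceil+2$, $Q=2^s$, and $K=2\cdot8^sk$. Apply Lemma~\ref{lem:label} $s$ times, with $\theta_0=k$ and $\theta_{i+1}=1+\theta_i/Q$.

All applications succeed with probability at least $3^{-s}$. In that case the $i$-th system has $N_i\le2^iN$ vertices and a suitable packing of value $F_i=4^{-i}N/(2k)\ge N_i/K$. Since $\theta_s\le4/3+k/Q^s<2$, each path of the last packing has at most one unlabeled edge. Label the remaining edges arbitrarily and delete the violating non-matching edges. These paths still obey \eqref{eq:pattern}, so they survive.

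Lemma~\ref{lem:full} now gains $\Omega(F_s/\log K)$ edges in expectation. Carry the matching back by Lemma~\ref{lem:label}~(P2), with $K'$ a large constant times $sK\log K$. This loses at most half of that gain. Keep the result only if it is a matching larger than $M$.
\end{proof}

The next lemma lets us compare additive errors with $\mu(G)$. It is the vertex reduction of~\cite{AJJST22}, in the form we need for general graphs.

\begin{lemma}\label{lem:reduce}
In $O(\log^2n)$ rounds, w.h.p., one can find an induced subgraph $G_0$ with $\mu(G_0)=\mu(G)$ and $O(\mu(G)\log n)$ vertices.
\end{lemma}
\begin{proof}
Let $S$ be the vertex set of a maximal matching. Its complement is independent. Repeat the following $r=\lceil\log_2n\rceil+2$ times: find a maximal matching between $S$ and the unselected vertices outside $S$, and select its ends outside $S$. Let $G_0$ be induced by $S$ and the selected vertices. It suffices to show that each subset of $S$ that can be matched into $V\setminus S$ can also be matched into the selected vertices.

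Otherwise such a subset contains a minimal set $A$ with fewer than $|A|$ selected neighbors. Let $A_i\subseteq A$ consist of the vertices that have an unselected neighbor outside $S$ after repetition $i$. Then $A_i\supseteq A_r\ne\emptyset$. All of $A_j$ is matched in repetition $j$. So at least $\sum_{j>i}|A_j|$ neighbors of $A$ are selected after repetition $i$, and none of them is adjacent to $A\setminus A_i$. By minimality, $A\setminus A_i$ has at least $|A|-|A_i|$ selected neighbors. Hence $|A_i|>\sum_{j>i}|A_j|$ for all $i$. This gives $|A_1|\ge2^{r-1}>n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Pass to $G_0$, with $N_0$ vertices, and write $\mu=\mu(G)$. Choose a power of two $k=O(\epsilon^{-1}\log n)$ with $N_0/k\le\epsilon\mu/8$. Start with $M=\emptyset$ and repeat the following phase.

Apply (K2) so that each edge is cut with probability at most $1/(2k)$. For this phase, ignore the cut edges and the ends of cut matching edges, although those vertices still relay messages. In each cluster, run the algorithm of Lemma~\ref{lem:gain} for every power of two up to $k$, and adopt the best result. A phase takes $\Oh(k)$ rounds.

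Suppose that $f=\mu-|M|>\epsilon\mu$. Among $f$ disjoint augmenting paths, at most $N_0/k\le f/8$ have more than $k$ vertices. Each other path lies within a cluster with probability at least $1/2$. Let $f_C$ be the number of these paths in a cluster $C$, and let $N_C$ be the number of its vertices that are not ignored. Clusters with $f_C<N_C/k$ hold at most $f/8$ paths. So the other clusters hold at least $f/4$ paths in expectation.

For each of those clusters, one of the tried values $k'$ satisfies $f_C/2\le N_C/k'\le f_C$. By Lemma~\ref{lem:gain}, the phase gains at least $f/\Xi$ edges in expectation, where $\Xi=\Oh(k)/k$.

The gap $f$ never increases. Hence the expectation of $f\cdot\mathbf 1[f>\epsilon\mu]$ shrinks by a factor $1-1/\Xi$ in every phase. After $O(\Xi\log n)$ phases we have $f\le\epsilon\mu$ w.h.p., since $f$ is an integer. The total number of rounds is $\Oh(k)=\Oh(1/\epsilon)$.
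\end{proof}

\section{Concluding Remarks}

We have shown that the exponent of $1/\epsilon$ in the randomized CONGEST complexity of approximate MCM in general graphs is $1$, once polylogarithmic factors in $n$ are ignored. We have not reached $\tilde O(1/\epsilon)$ rounds. The subpolynomial loss has two sources: the factor $O(\log^2T)$ per level in Lemma~\ref{lem:blossom}, and the constant factors per application of Lemma~\ref{lem:label}.

Two other questions remain open. One is whether the algorithm can be derandomized; our analysis relies on fixing the blossoms before the random choices are made. The other is the weighted problem, where improvements may use alternating cycles, for which leg systems are not valid.

\end{document}
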